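# Filling functions of metabelian groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** The filling function $FV^{k+1}_G$ of a group $G$ measures the volume needed to fill $k$-cycles. We prove that every metabelian group of type $FP_{k+1}$ satisfies $FV_G^{k+1}(\ell)\le\exp(C\ell^{1/k})$, a bound which is optimal for each $k$. If the commutator subgroup is a torsion group, the filling functions are polynomially bounded. For the larger class of expansive metabelian groups, we determine the first dimension in which polynomial bounds fail.

## 1 Introduction

Isoperimetric inequalities are among the basic invariants of the large-scale geometry of a group. In dimension one they concern the area of loops and are tied to the word problem. In dimension $k$ they concern the volume of chains with a given boundary, and they make sense as soon as the group is of type $FP_{k+1}$.

Higher-dimensional inequalities are usually obtained from an action on a Lie group or on a nonpositively curved space. A general metabelian group comes with no such model. It is described by a module over a ring of Laurent polynomials, which may have infinite rank and any Krull dimension. In dimension one, Wang [Wa] gave a general upper bound and asked whether an exponential one always holds. We are not aware of a general estimate in any higher dimension.

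This article gives the optimal estimate in all dimensions: a metabelian group of type $FP_{k+1}$ fills $k$-cycles of volume $\ell$ with volume at most $\exp(C\ell^{1/k})$ (Theorem 4.5). For $k\ge2$ the same bound follows for the $k$-dimensional Dehn function; for $k=1$ we treat only homological fillings. We also characterize polynomial filling when the annihilator of the module has no zero on the unit torus (Theorem 4.7). Without that assumption, the characterization is not addressed here.

The main obstacle is that relations of the module can move a generator only in certain directions of the abelian quotient. A chain may extend in all directions at once. We get around this by subdividing each $m$-cell into cells which involve at most $m$ regions of the quotient. A convexity condition then places each piece in a smaller ball. Coefficients are controlled throughout by division with respect to weighted norms.

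*Related works.* Shrinking balls in the abelian quotient is the method of Bieri and Strebel [BS] for finite presentability. Tameness and its link with higher finiteness properties come from Bieri and Groves [BG]. Our set of weights is a variant of the adelic amoeba of [EKL], and Gröbner division was applied to Dehn functions in [Wa].

The influence of torsion on the filling of loops was observed by Kassabov and Riley [KR] and by Cornulier and Tessera [CT]. In higher dimensions, Gromov [Gr] and Young [Yo] studied the groups $\mathrm{Sol}_{2k+1}$. Sauer and Weis [SW] prove polynomial bounds for extensions with finitely generated, polynomially distorted kernel. For $S$-arithmetic groups, Köhl [Kö] obtains the growth $\exp(\ell^{1/k})$ in the critical dimension. His descent, like ours, takes logarithmically many steps of bounded cost.

*Structure of the article.* The estimates on modules are collected in §2. In §3 we build a complex whose cells have a radius and a height, and we show how to reduce both. The main theorems are proved in §4. Examples, including those showing optimality, are given in §5.

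*Notations.* We set $\Lambda=\mathbb Z[X_1^{\pm1},\dots,X_n^{\pm1}]$ and write its monomials as $\mathbf X^v$, $v\in\mathbb Z^n$. The closed Euclidean balls of $\mathbb R^n$ are $\mathbb B(o,R)$, and $\mathbb S$ is the unit sphere. On a free abelian group with a basis, $\|\cdot\|$ is the $\ell^1$-norm, also called the *mass*. For a homotopy $h$ on a complex, we put $T_h=1-dh-hd$; thus $T_{h'}T_h=T_{h+h'T_h}$. The letter $C$ denotes constants which may change from line to line.

## 2 Modules over Laurent polynomials

We fix a finitely generated group $G$ and an exact sequence
$$1\to A\to G\to\mathbb Z^n\to1,\qquad g\mapsto\bar g,$$
with $A$ abelian. Then $A$ is a finitely generated $\Lambda$-module; let $\mathfrak a$ be its annihilator. We also fix $m\ge1$. Estimates are needed only in degrees at most $m+2$, and constants may depend on $G$ and $m$.

### 2.1 Places and weights

**Definition 2.1.** A *place* is a multiplicative and subadditive map $|\cdot|:\Lambda\to\mathbb R_{\ge0}$ which vanishes on $\mathfrak a$ and satisfies $|1|=1$. Its *weight* is the vector $\chi\in\mathbb R^n$ such that $|\mathbf X^v|=e^{\chi\cdot v}$. For $b>0$, let $Z_b$ be the set of $u\in\mathbb S$ such that $bu$ is a weight. We put
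$$Z_\infty=\bigcap_b Z_b,\qquad Z_+=\bigcup_bZ_b.$$

If $|\cdot|$ is a place and $0<t\le1$, so is $|\cdot|^t$. Hence $Z_b$ decreases as $b$ increases. We shall use the weighted norms $\|\sum a_v\mathbf X^v\|_\chi=\sum|a_v|e^{\chi\cdot v}$.

**Lemma 2.2.** (1) A vector $\chi$ is not a weight if and only if some $\lambda\in1+\mathfrak a$ satisfies $\|\lambda\|_\chi<1$. In particular, the set of weights and the sets $Z_b$ are closed.

(2) If $u\in\mathbb S\setminus Z_b$, there are $N\ge1$ and $\lambda\in1+\mathfrak a$ such that $\|\lambda\|\le e^{bN}$ and $u\cdot v\le-N$ for all monomials $\mathbf X^v$ of $\lambda$.

*Proof.* (1) A place of weight $\chi$ gives $1=|\lambda|\le\|\lambda\|_\chi$ on $1+\mathfrak a$. Conversely, suppose that no $\lambda$ exists. The completion of $\Lambda/\mathfrak a$ for the quotient seminorm is then a nonzero commutative Banach ring. Such a ring has a multiplicative seminorm bounded by its norm [Be, Theorem 1.2.1]. Applying the bound to $\mathbf X^{\pm v}$ shows that the weight is $\chi$.

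(2) Choose $0<t<b$ such that $tu$ is not a weight, and $\lambda_0\in1+\mathfrak a$ with $\|\lambda_0\|_{tu}<1$. Since coefficients are integers, the monomials of $\lambda_0$ satisfy $u\cdot v<0$. Starting from $1$, repeatedly multiply by $\lambda_0$ all terms with $u\cdot v>-N$. This process stops and never increases $\|\cdot\|_{tu}$. The result $\lambda$ is supported in $-N-C\le u\cdot v\le-N$. So $\|\lambda\|\le e^{t(N+C)}\le e^{bN}$ for $N$ large. ∎

**Definition 2.3.** A subset of $\mathbb S$ is *$m$-tame* if $0$ is not a convex combination of at most $m$ of its points. The module $A$ is *expansive* if $\mathfrak a$ has no zero on the unit torus of $(\mathbb C^\times)^n$.

**Lemma 2.4.** (1) If $Z_\infty$ is $m$-tame, so is $Z_b$ for some $b$.

(2) If $u\in Z_\infty$ and $t>0$, then $tu$ is the weight of an ultrametric place.

(3) If $A$ is expansive, there are an integer $N\ge1$ and $\nu\in\Lambda$ with $N-\nu\in\mathfrak a$ and $\|\nu\|\le N/2$. Moreover $Z_+$ is closed.

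*Proof.* Statement (1) follows from compactness. For (2), choose places $|\cdot|_j$ of weight $ju$ and take an ultralimit of $|\cdot|_j^{t/j}$. It is finite since $|x|_j\le\|x\|_{ju}$, and ultrametric since $2^{t/j}\to1$.

For (3), let the $f_i$ generate $\mathfrak a$. The element $f=\sum f_i(\mathbf X)f_i(\mathbf X^{-1})$ does not vanish on the unit torus, so it is invertible in $\ell^1(\mathbb Z^n)$ by Wiener's lemma. Approximate its inverse by $f'/N$ with $f'\in\Lambda$, and put $\nu=N-ff'$.

By Ostrowski's theorem, a place which is not ultrametric is a power of a place given by a complex zero of $\mathfrak a$. The weight $\chi$ of the latter satisfies $N\le\|\nu\|_\chi$, so $|\chi|\ge b_0$ for a fixed $b_0>0$. All positive powers of an ultrametric place are places. Thus $Z_+=Z_{b_0}$. ∎

### 2.2 A resolution

Let $\tilde A=I_G/I_AI_G$, where $I$ denotes augmentation ideals. We recall the Magnus embedding. There is an exact sequence of $\Lambda$-modules
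$$0\to A\to\tilde A\xrightarrow{\ \varepsilon\ }I_{\mathbb Z^n}\to0,$$
and $g\mapsto g-1$ identifies $G$ with the preimage of $\{\mathbf X^v-1:v\in\mathbb Z^n\}$. We regard $G$ as a subset of $\tilde A$. Then $\varepsilon(g)=\mathbf X^{\bar g}-1$ and $gg'=g+\mathbf X^{\bar g}g'$.

Let $F$ be a resolution of $A$ by finitely generated free modules. Let $E_j$ be the module of $(j+1)$-chains of the unit cubulation of $\mathbb R^n$, so that $E$ resolves $I_{\mathbb Z^n}$. The horseshoe lemma gives a resolution $\tilde F=F\oplus E$ of $\tilde A$, with subcomplex $F$ and quotient $E$. For $x\in\tilde F_0$, we write $[x]$ for its class in $\tilde A$, and we put $\partial x=\varepsilon[x]\in\Lambda$.

For each element $e$ of a $\Lambda$-basis, choose a finite set $\operatorname{supp}e\subset\mathbb Z^n$ containing $0$. The $\mathbb Z$-basis element $\mathbf X^ve$ is *located at* $v$ and has support $v+\operatorname{supp}e$. The support of a chain is the union of the supports of its terms. By induction on the degree, we arrange that $\operatorname{supp}\partial e\subset\operatorname{supp}e$ in positive degrees.

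We also need a contraction $\gamma$ of the cubical chain complex onto the vertex $0$. The radial projections onto the balls $\mathbb B(0,t)$, $t\in\mathbb N$, are $1$-Lipschitz, and consecutive ones are at distance at most $1$. Choose cellular approximations which fix the cubes inside the ball. Consecutive approximations are joined by chain homotopies of bounded norm, supported near their images and vanishing on the cubes inside the smaller ball. Let $\gamma$ be the sum of these homotopies. It sends a cube at $v$ to a chain of mass at most $C(1+|v|)$, within bounded distance of the segment $[0,v]$.

We view $\gamma$ as a map $\Lambda\to\tilde F_0$ and $\tilde F_j\to\tilde F_{j+1}$ which vanishes on $F$. Then
$$\psi=1-\partial\gamma-\gamma\partial$$
maps $\tilde F$ into $F$.

### 2.3 Division

The next proof combines Gröbner division with the weighted norms used in the division theorems of Grauert and Hironaka.

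**Proposition 2.5.** Let $R\ge2$ and let $x\in\partial\tilde F_{j+1}$ be supported in $\mathbb B(0,R)$. Then $x=\partial y$, with $y$ supported in $\mathbb B(0,CR)$ and $\|y\|\le e^{CR}\|x\|$.

*Proof.* After a translation by $O(R)$, we may assume that $x$ belongs to the $\mathbb Z[X_1,\dots,X_n]$-module of boundaries with nonnegative exponents. Order monomials by degree, then lexicographically, then by basis element. This module has a finite strong Gröbner basis $f_1,\dots,f_s$: the leading term of any nonzero element is a multiple of that of some $f_i$ (see [AL, §4.5]).

Give $\mathbf X^ve$ the norm $\exp(\beta\cdot v+\beta_e)$, with all parameters positive. We can choose the parameters to induce the monomial order on the finitely many monomials of the $f_i$. After scaling them, the tail of each $f_i$ has weighted norm at most half that of its leading monomial.

Cancelling a leading term by subtracting $a\mathbf X^vf_i$ now lowers the weighted norm by at least $|a|/2$, and does not raise the degree. Division therefore expresses $x$ as a combination of the $f_i$, with coefficients of degree $O(R)$ and total mass at most $e^{CR}\|x\|$. Replace each $f_i$ by a fixed preimage. ∎

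**Lemma 2.6.** Assume that $A$ is expansive. Let $R\ge2$, and let $y\in\tilde F_j$ be supported in $\mathbb B(0,R)$, with $\|y\|\le e^R$. Then some $y'\in y+\partial\tilde F_{j+1}$ is supported in $\mathbb B(0,CR)$ and satisfies $\|y'\|\le R^C(1+\|\partial y\|)$.

*Proof.* Since $y-\partial\gamma y=\gamma\partial y+\psi y$, it suffices to treat $y\in F_j$. Take $N,\nu$ as in Lemma 2.4, and a $\Lambda$-linear homotopy $h$ on $F$ with $\partial h+h\partial=N-\nu$. Write $y=Ny_1+y_0$, rounding the coefficients of $y/N$ toward zero. Then
$$y-\partial hy_1=y_0+\nu y_1+h\partial y_1,\qquad N\partial y_1=\partial y-\partial y_0.$$
The new chain has mass at most $\frac12\|y\|+C(\|\partial y\|+\|y_0\|)$, and its support has grown by a bounded distance. Repeat this $2\lceil R\rceil$ times. At each step $\|y_0\|\le CR^n$, whence the result. ∎

## 3 Reduction of chains

### 3.1 About cells

Let $\mathcal B$ be the homogeneous bar resolution of $G$, whose basis consists of the simplices $(g_0,\dots,g_p)$.

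**Definition 3.1.** The *size* of $g\in G$ is the least integer $R\ge2$ such that $|\bar g|\le R$ and $g=[x]$ for some $x\in\tilde F_0$ with $\operatorname{supp}x\subset\mathbb B(0,R)$ and $\|x\|\le e^R$. The size of a simplex is the largest size of the $g_i^{-1}g_j$, $i\le j$.

Size is at most linear in word length, and only finitely many elements have a given size.

Let $M_\bullet$ be the simplicial module attached to $\tilde F$ by the Dold–Kan correspondence. An element $x\in M_q$ is a family $x_J\in\tilde F_{|J|-1}$, indexed by the nonempty subsets $J=\{j_0<j_1<\cdots\}$ of $\{0,\dots,q\}$, such that
$$\partial x_J=\sum_i(-1)^ix_{J\setminus\{j_i\}}\qquad(|J|\ge2).$$
The components with $0\in J$ can be chosen freely and determine the others. The support of $x$ is the union of the supports of its components, and its norm is the sum of their norms. All the $x_{\{j\}}$ have the same class $[x]\in\tilde A$.

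**Definition 3.2.** A *cell* of bidegree $(p,q)$ is a tuple $\sigma=(g;x_1,\dots,x_p)$, with $g\in G$ and $x_i\in M_q$, such that
$$g_i=g+[x_1]+\dots+[x_i]\in G\qquad(0\le i\le p).$$
Its *support* is the union of the points $\bar g_i$ and the sets $\operatorname{supp}x_i$. Its *radius* is that of the smallest ball containing its support. Its *height* is $1+\sum\|x_i\|$.

The cells form a basis of a double complex $\mathcal C$. The differential $d'$ is the bar differential, which omits one $g_i$ at a time. The differential $d''$ is $(-1)^p$ times the alternating sum of the faces of $M_\bullet$, applied to all the $x_i$. We put $d=d'+d''$. Passing to a face increases neither the support nor the height.

The group $G$ acts freely on cells. There is an equivariant chain map $\operatorname{pr}:\mathcal C\to\mathcal B$ which sends $\sigma$ to $(g_0,\dots,g_p)$ if $q=0$, and to $0$ otherwise. A cell of radius $R$ and height $H$ projects to a simplex of size at most $\max(2R,\log H)+2$.

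The size, radius or height of a chain is the maximum over its terms. An operator has mass at most $C$ if the image of each basis element does. We also use the homogeneous notation
$$\langle g\mid y_0,\dots,y_p\rangle=(g+[y_0];\,y_1-y_0,\dots,y_p-y_{p-1}).$$

### 3.2 Lifting

We recall two formulas of homological perturbation theory.

**Lemma 3.3.** Let $\mathcal D$ be a first quadrant double complex.

(1) Let $\alpha$ be a chain map from $\mathcal D$ to a complex $\mathcal E$, vanishing for $q>0$. Suppose that $\iota:\mathcal E_p\to\mathcal D_{p,0}$ and a map $\kappa$ of bidegree $(0,1)$ satisfy $\alpha\iota=1$ and $d''\kappa+\kappa d''=1-\iota\alpha$. Then $\sum_{i\ge0}(-\kappa d')^i\iota$ is a chain map and a section of $\alpha$.

(2) Let $h$ have bidegree $(1,0)$. Put $\pi=1-d'h-hd'$, $\xi=-d''h-hd''$ and $\mathcal H=h\sum_{i=0}^m(\pi+\xi)^i$. In total degrees at most $m$, the map $T_{\mathcal H}$ is the sum of the words of length $m+1$ in $\pi,\xi$ which contain $\pi$.

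*Proof.* For (1), put $s_i=(-\kappa d')^i\iota$. Induction gives $d''s_{i+1}+d's_i=s_id$. For (2), we have $T_{\mathcal H}=(\pi+\xi)^{m+1}$, and $\xi$ lowers $q$. ∎

**Proposition 3.4.** The chain map $\operatorname{pr}$ has an equivariant section $\mathsf s$ of bounded mass, which sends simplices of size at most $R$ to chains of radius at most $CR$ and height at most $e^{CR}$. If $A$ is expansive, the height bound can be replaced by $R^C$.

*Proof.* Choose for each $g\in G$ a representative as in Definition 3.1. Choose for each boundary in $\tilde F$ a preimage as in Proposition 2.5. In the expansive case, improve both choices by Lemma 2.6. Translating the representatives of the $g_{i-1}^{-1}g_i$ gives lifts $b_i$ of $g_i-g_{i-1}$. We set $\iota(g_0,\dots,g_p)=(g_0;b_1,\dots,b_p)$.

To define $\kappa$ on a cell with $g_0=1$, extend each $x_i$ to a new first vertex $*$, with component $b_i$ there. The components indexed by $\{*\}\cup J$ are defined by induction on $|J|$. The required boundary is known at each stage, it lies in the image of $\partial$ by exactness, and we take its chosen preimage. This is compatible with faces. Multiply by $(-1)^p$ and extend equivariantly.

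Lemma 3.3(1) gives $\mathsf s$. Only boundedly many divisions occur, which proves the estimates. ∎

### 3.3 Reduction of the radius

**Proposition 3.5.** Let $Z\subset\mathbb S$ be closed and $m$-tame. There is a constant $c$, depending only on $Z$ and $m$, with the following property.

Suppose $Z_b\subset Z$, and let $\epsilon>0$. There are $\vartheta\in(0,\epsilon)$ and $C$ such that, for all large $R$, there is an equivariant homotopy $\mathcal H$ on the cells of degree at most $m$ and radius at most $R$ satisfying:

1. $\mathcal H$ has mass at most $C$ and multiplies heights by at most $R^Ce^{cb\vartheta R}$;
2. $\mathcal H$ increases radii by at most $\epsilon R$;
3. the values of $T_{\mathcal H}$ have radius at most $(1-\vartheta)R$.

*Proof.* Choose $\eta\in(0,1)$ such that the convex hull of any $m$ points of the closed $\eta$-neighbourhood $Z'$ of $Z$ is at distance at least $\eta$ from $0$. We work with the scales
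$$L=\theta R,\qquad D=\theta^2R,$$
where $\theta$ will be small and $R$ large in terms of $\theta$. The letter $K$ denotes constants independent of both $\theta$ and $R$, whereas $C$ may depend on $\theta$.

Call an operator *inward* if, for every basis element $\sigma$ and every point $v'$ in the support of its image, there is $v\in\operatorname{supp}\sigma$ with
$$|v'|\le|v|+KD,\qquad\operatorname{dist}(v',[0,v])\le KL.$$
Call a cell *good* if its support lies in $\mathbb B(0,R+KD)$, and the part outside $\mathbb B(0,R-L+KD)$ is covered by at most $m$ balls $\mathbb B(Ru,KL)$ with $u\in Z'$.

Up to increasing $K$, inward operators are stable under composition and preserve good cells. Indeed, if $v'$ lies outside the inner ball, then so does $v$ (for the old constant), and $|v'-v|=O(L)$.

*Good cells have smaller radius.* Choose $u^*\in\mathbb S$ with $u^*\cdot u\ge\eta$ for the at most $m$ directions $u$ involved. An outer point $v$ of the support satisfies
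$$|v-\tfrac L2u^*|^2\le(R+KD)^2-\eta LR+(K+1)L^2=R^2\bigl(1-\eta\theta+O(\theta^2)\bigr).$$
An inner point is within $R-L/2+KD$ of $\frac L2u^*$. For small $\theta$, good cells thus have radius at most $(1-\vartheta)R$, where $\vartheta=\eta\theta/4$.

*Step 1: pushing in $F$.* Let $Y$ be the compact set of unit vectors at distance at least $\eta$ from $Z$. Apply Lemma 2.2(2) at each point of $Y$. By compactness, for small $\zeta>0$, a maximal $\zeta$-separated set $u_1,\dots,u_s$ in $Y$ comes with $\lambda_j\in1+\mathfrak a$ and $N_j\ge1$ such that $\|\lambda_j\|\le e^{bN_j}$ and
$$u\cdot v\le-N_j/2$$
for all monomials $\mathbf X^v$ of $\lambda_j$ and all $u\in\mathbb S$ with $|u-u_j|\le3\zeta$. Choose $\Lambda$-linear homotopies $h_j$ on $F$ with $\partial h_j+h_j\partial=1-\lambda_j$. These data do not depend on $\theta$ or $R$.

Let $U_j$ be the set of vectors of length at least $R/2$ whose direction is within $2\zeta$ of $u_j$. Let $\mathbf 1_j$ be the projection onto the basis elements located in $U_j$. Put
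$$t_j=\lceil4L/N_j\rceil,\qquad k_j=(1+\lambda_j+\dots+\lambda_j^{t_j-1})\,h_j\mathbf 1_j,\qquad\phi_j=T_{k_j}.$$
On basis elements with support inside $U_j$, we have $\phi_j=\lambda_j^{t_j}$. On those with support disjoint from $U_j$, we have $k_j=0$ and $\phi_j=1$.

These operators move points by at most $KL$. Within $KL$ of $U_j$, multiplication by $\lambda_j$ lowers the distance to $0$ by at least $N_j/3$, provided $\theta$ is small and $R$ large. Hence $k_j$ and $\phi_j$ increase the distance to $0$ by at most a constant. In particular they are inward, and so are
$$\phi=\phi_s\cdots\phi_1=T_k,\qquad k=\sum_jk_j\phi_{j-1}\cdots\phi_1.$$

Consider a basis element located at $v$. Only the indices $j$ with $u_j$ within $3\zeta$ of the direction of $v$ act on it or on its successive images. There are at most $7^n$ such indices. So $k$ and $\phi$ have norm at most $R^Ce^{c_1bL}$, with $c_1=4\cdot7^n$.

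If $|v|\ge R-L$ and $v$ has direction in $Y$, all these images stay inside one $U_j$. The corresponding factor is then $\lambda_j^{t_j}$, and $\phi$ lowers the distance to $0$ by at least $L$. We conclude:

$(*)$ If $x\in F$ is supported in $\mathbb B(0,R+KD)$, then, for a larger $K$, the part of $\operatorname{supp}\phi x$ outside $\mathbb B(0,R-L+KD)$ lies within $KL$ of $RZ'$.

*Step 2: a homotopy centred at $0$.* We apply three homotopies in succession to the cells supported in $\mathbb B(0,2R)$.

(a) Regard $\gamma(\mathbf X^{\bar g_i})\in\tilde F_0$ as a constant element of $M_q$. The usual prism joins $\langle g\mid y_0,\dots,y_p\rangle$ to the cell obtained by replacing each $y_i$ with $y_i-\gamma(\mathbf X^{\bar g_i})$. It is compatible with both kinds of faces. In the resulting cell, all the $\bar g_i$ vanish.

(b) Replace $\tilde F_0$ by $\ker\partial$. On this subcomplex of $\tilde F$, the map $\gamma+k\psi$ is a chain homotopy from $1$ to $\phi\psi$. Through the Alexander–Whitney map of $\Delta^1\times\Delta^q$, it induces a simplicial homotopy by additive maps which preserve $[x]$. Up to sign, each nonzero component of their values is a component of $x$, or the image of one under $\phi\psi$ or $\gamma+k\psi$. Apply these maps to all the $x_i$ simultaneously. We arrive at cells whose components lie in $F$. If the original cell was supported in $\mathbb B(0,R+KD)$, their supports are as in $(*)$.

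(c) Partition $\mathbb R^n$ into boxes of side $L$. Split the free components $x_J$, $0\in J$, according to the boxes in which their terms are located. For fixed $q$, this decomposes the relevant subgroup of $M_q$ as a direct sum $\bigoplus_aM^{(a)}$, with a number of summands bounded in terms of $\theta$.

Its homogeneous bar complex is the chain complex of a product of simplicial sets. The Eilenberg–Zilber theorem gives a natural $d'$-homotopy $h$ from the identity to the composite $\pi$ of the Alexander–Whitney and shuffle maps. By naturality, these maps commute with translations, and so act on cells. Each new vertex has the form $\sum_ay_{i(a)}^{(a)}$, where the $y_i=\sum_ay_i^{(a)}$ are the old vertices. Thus $h$ and $\pi$ have bounded mass, do not enlarge supports, and multiply heights by at most $C$.

A $p$-simplex occurring in the image of $\pi$ is constant in all but at most $p$ factors. Its support lies in the union of $\{0\}$ and a bounded neighbourhood of $p$ boxes. Lemma 3.3(2) now gives a homotopy for $d$, ending in cells supported in the union of $\{0\}$ and a bounded neighbourhood of at most $m$ boxes.

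Combining (a), (b) and (c), we obtain an $A$-equivariant inward homotopy $\mathcal H_0$ of bounded mass. It multiplies heights by at most $R^Ce^{c_1bL}$. In degrees at most $m$, the map $T_{\mathcal H_0}$ sends cells supported in $\mathbb B(0,R+KD)$ to combinations of good cells.

For $o\in\mathbb R^n$, choose $g$ with $\bar g=\lfloor o\rfloor$ and put $\mathcal H_o=g\mathcal H_0g^{-1}$. This does not depend on $g$. It has the same properties with respect to the centre $o$.

*Step 3: choosing the centres coherently.* Let $\mathcal K$ be the complex spanned by the tuples $(o_0,\dots,o_r)$ of points of $\mathbb R^n$. In $\mathcal C\otimes\mathcal K$, consider the subcomplex spanned by the $\tau\otimes(o_0,\dots,o_r)$ such that $\operatorname{supp}\tau\subset\mathbb B(o_i,R)$ for all $i$. We regard it as a double complex with second degree $r$. Let $\alpha$ be the map to $\mathcal C$ induced by the augmentation of $\mathcal K$.

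For a cell $\tau$ of radius at most $R$, the admissible centres form a convex set of diameter at most $2R$. This set contains the centre $o_\tau$ of the smallest ball enclosing $\operatorname{supp}\tau$, and $o_\tau$ lies in the convex hull of $\operatorname{supp}\tau$. Put $\iota\tau=\tau\otimes(o_\tau)$. Define $\kappa$ by contracting tuples linearly to $o_\tau$ with $\lceil2R/D\rceil$ successive prisms, and then coning the constant tuple. It has bounded mass and increases the diameter of tuples by at most $D$.

Lemma 3.3(1) gives an equivariant section $\mathsf s'$ of $\alpha$ over the cells of radius at most $R$, of bounded mass. In each term $\tau\otimes(o_0,\dots,o_r)$ of $\mathsf s'\sigma$, the cell $\tau$ is a face of $\sigma$. The $o_i$ lie in the convex hull of $\operatorname{supp}\sigma$ and within $mD$ of each other.

Apply Lemma 3.3(2) in $\mathcal C\otimes\mathcal K$ to
$$h\bigl(\tau\otimes(o_0,\dots,o_r)\bigr)=\mathcal H_{o_0}\tau\otimes(o_0,\dots,o_r).$$
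Call the resulting homotopy $\widehat{\mathcal H}$, and set $\mathcal H=\alpha\widehat{\mathcal H}\mathsf s'$.

Moving the centre by $mD$ affects the notions of inward operator and good cell only through $K$. So all the cells encountered stay in $\mathbb B(o_0,R+KD)$, where the operators are defined. Each word in $T_{\widehat{\mathcal H}}$ contains some $T_{\mathcal H_{o_i}}$, followed only by inward operators. It therefore produces good cells, which proves (3).

Each word uses at most $m+1$ of the homotopies $\mathcal H_{o_i}$. This proves (1) with $c=4(m+1)c_1/\eta$. Finally, $\mathcal H\sigma$ is supported within $KL$ of the convex hull of $\operatorname{supp}\sigma$. This proves (2) for small $\theta$. ∎

**Corollary 3.6.** Keep $Z,b,c$ as above and let $0<\epsilon\le\frac14$. There are $C,R_0$ with the following property. Let $R\ge R'\ge R_0$. Let $y$ be a chain of degree at most $m$, radius at most $R$ and height at most $H$, such that $dy$ has radius at most $R'/2$.

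Then there is a chain $w$ of radius at most $(1+\epsilon)R$ such that $y-dw$ has radius at most $R'$. Both $w$ and $y-dw$ have
$$\text{mass}\le(2R/R')^C\|y\|,\qquad\text{height}\le H\exp(cbR+C\log^2R).$$

*Proof.* Put $R_i'=(1-\vartheta)^iR$ and $y_0=y$. As long as $R_i'>R'$, use the homotopy $\mathcal H$ at scale $R_i'$ to define
$$y_{i+1}=y_i-d\mathcal Hy_i=T_{\mathcal H}y_i+\mathcal Hdy.$$
Both terms on the right have radius at most $R_{i+1}'$. Let $w$ be the sum of the $\mathcal Hy_i$. The estimates hold because there are $O(\log(2R/R'))$ steps and $\sum\vartheta R_i'\le R$. ∎

### 3.4 Reduction of the height

**Proposition 3.7.** For each $R_0$ there is $C$ with the following property. For all $H\ge2$, there is an equivariant homotopy $\mathcal H$ on the cells of degree at most $m$, radius at most $R_0$ and height at most $H$, such that:

1. $\mathcal H$ has mass at most $H^C$, does not enlarge supports, and multiplies heights by at most $C$;
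2. the values of $T_{\mathcal H}$ have height at most $C$.

*Proof.* Let $\sigma=\langle g\mid y_0,\dots,y_p\rangle$ with $y_0=0$. For $t$ in the interior of $\Delta^p$, choose $y(t)\in M_q$, supported in $\operatorname{supp}\sigma$, such that
$$\varepsilon[y(t)]=0,\qquad\Bigl\|y(t)-\sum t_iy_i\Bigr\|\le C.$$
This is possible because each $\varepsilon[y_i]$ has mass at most $2$, and only finitely many supports occur up to translation. Make the choices equivariantly, with $y(t)=0$ if $p=0$. For $t$ in an open face with first vertex $i$, use $y_i$ plus the choice made for that face.

An affine simplex $(t^0,\dots,t^r)$ of $\Delta^p$ now gives a cell $\langle g\mid y(t^0),\dots,y(t^r)\rangle$, compatibly with $d'$. Apply this to the $N$-fold barycentric subdivision and to its standard homotopy. We obtain maps $\pi$ and $h$ with $\pi=1-d'h-hd'$, of mass at most $C^N$. They do not enlarge supports, and they multiply heights by a constant independent of $N$.

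For a suitable $N=O(\log H)$, the map $\pi$ sends cells of height at most $C^{m+1}H$ to cells of bounded height. We conclude by Lemma 3.3(2). ∎

## 4 Filling functions

### 4.1 Fillings in the bar resolution

Let $G$ be of type $FP_{k+1}$, with $k\ge1$. Choose a free $\mathbb ZG$-resolution $P$ of $\mathbb Z$ with finite bases up to degree $k+1$. The homological filling function is
$$FV_G^{k+1}(\ell)=\sup_{\substack{z\in P_k,\ dz=0\\ \|z\|\le\ell}}\ \min_{dy=z}\|y\|.$$
Its growth type does not depend on $P$. Restricting $P$ shows that it is unchanged on passing to a subgroup of finite index. Any finitely generated metabelian group has a finite index subgroup of the form considered in §2, with $A$ the commutator subgroup of the original group.

**Lemma 4.1.** (1) There is $R_1$ with the following property. Suppose that all $k$-cycles of $\mathcal B$ of size at most $R_1$ and mass at most $\ell$ have fillings of uniformly bounded size and of mass at most $f(\ell)$. Then $FV_G^{k+1}(\ell)\le Cf(C\ell)+C\ell$.

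(2) For each $R_1$, there is $C$ such that every $k$-cycle of $\mathcal B$ of size at most $R_1$ and mass at most $\ell$ has a filling of size at most $C$ and mass at most $C\,FV_G^{k+1}(C\ell)+C\ell$.

*Proof.* Transport cycles and fillings by equivariant chain homotopy equivalences between $P$ and $\mathcal B$. Only finitely many orbits of basis elements are involved, so all the maps and homotopies used are bounded. ∎

The next lemma is the source of the exponent $1/k$. Its proof uses the minimal separating sets of Papasoglu [Pa].

**Lemma 4.2.** For each $R_1$ there is $C$ such that every $k$-cycle $z$ of $\mathcal B$, of size at most $R_1$ and mass $\ell\ge1$, has a filling of mass at most $C\ell$ and size at most $C\ell^{1/k}$.

*Proof.* Choose a word metric in which the simplices of $z$ have diameter at most $1$. Write $B(g,t)$ and $S(g,t)$ for its balls and spheres. Let $W_0$ be the vertex set of $z$, and choose an integer $r\le C\ell^{1/k}$ with $\binom{r+k}k>|W_0|$.

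Inductively, let $W_{i+1}\subset W_i$ have minimal cardinality subject to the following condition: the components of the subgraph induced on $W_i\setminus W_{i+1}$ have diameter at most $2r$ in $G$. For $t\le r$, replacing $W_{i+1}\cap B(g,t)$ by $W_i\cap S(g,t)$ preserves this condition. Minimality gives
$$|W_{i+1}\cap B(g,t)|\le|W_i\cap S(g,t)|.$$
If $g\in W_k$, summing these inequalities $k$ times gives $|W_0|\ge\binom{r+k}k$. Hence $W_k$ is empty.

Move every vertex to a chosen point of its component in $W_i\setminus W_{i+1}$. A prism of mass $O(\ell)$, with simplices of diameter $O(r)$, joins $z$ to the resulting cycle $z'$. There are $k$ values of $i$, and each simplex has $k+1$ vertices. So every simplex of $z'$ has a repeated vertex.

Thus $z'$ vanishes in the complex of oriented chains. The standard equivalence between ordered and oriented chains has a homotopy of bounded mass, carried by the vertex set of each simplex. It provides the required filling of $z'$. ∎

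### 4.2 An obstruction

Let $Z$ be $Z_+$ or $Z_\infty$, and assume that $Z$ is $(m-1)$-tame but not $m$-tame. There are then places $|\cdot|_1,\dots,|\cdot|_m$ with nonzero weights such that $\chi_1+\dots+\chi_m=0$. Their directions $u_i$ are distinct, and any $m-1$ of them lie in an open half-space. Put $s=\sum|\chi_i|$.

If $Z=Z_\infty$, we take the places to be ultrametric and allow any real $T\ge1$. If $Z=Z_+$, we set $T=1$. In both cases the $|\cdot|_i^T$ satisfy the triangle inequality.

**Lemma 4.3.** There are linear forms $\omega_T:\mathcal B_m\to\mathbb R$ vanishing on cycles, and constants $C$ and $0<\eta\le\frac14$ independent of $T$, with the following properties.

(1) For a cell $\sigma$ of radius $R$ and height $H$, we have $|\omega_T(\operatorname{pr}\sigma)|\le(CH^me^{sR})^T$. The factor $H^m$ can be omitted in the ultrametric case. On simplices of size $R$, we have $|\omega_T|\le e^{CRT}$.

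(2) For $r$ large, there is a chain $y_r\in\mathcal C_{m,0}$, of bounded mass and height and independent of $T$, such that $\omega_T(\operatorname{pr}y_r)\ge(e^{sr}/C)^T$ and $dy_r$ has radius at most $(1-2\eta)r$.

*Proof.* Let $\mathfrak p_i$ be the kernel of the $i$-th place and $\mathbb K_i$ the fraction field of $\Lambda/\mathfrak p_i$. Since $\mathfrak p_i\supset\mathfrak a$, we have $A\otimes\mathbb K_i\ne0$. Since $\chi_i\ne0$, the augmentation ideal becomes free after localization at $\mathfrak p_i$, and the sequence of §2.2 splits there. Hence there are a $\Lambda$-linear map $p_i:\tilde A\to\mathbb K_i$ and a basis element $e_i\in F_0$ with $p_i[e_i]\ne0$. Define
$$\omega_T(g_0,\dots,g_m)=\prod_{i=1}^m\bigl(|p_i(g_i)|_i^T-|p_i(g_{i-1})|_i^T\bigr).$$
This is a cup product of coboundaries, so it vanishes on cycles.

Suppose that $\sigma=(g;x_1,\dots,x_m)$ is supported in $\mathbb B(o,R)$. Then
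$$|p_i[x_i]|_i\le CH\exp(\chi_i\cdot o+|\chi_i|R),$$
without the factor $H$ in the ultrametric case. Multiplying and using $\sum\chi_i=0$ gives the first bound. A simplex of size $R$ is the projection of a cell of radius at most $2R$ and height at most $1+me^R$. This proves (1).

For (2), put $a_i=\mathbf X^{\lfloor ru_i\rfloor}e_i$ and
$$y_r=\sum_{\rho\in\mathfrak S_m}\operatorname{sgn}(\rho)\,(1;a_{\rho(1)},\dots,a_{\rho(m)}).$$
We have $|p_i[a_i]|_i\ge e^{|\chi_i|r}/C$. For $j\ne i$, the ratio $|p_i[a_j]|_i/|p_i[a_i]|_i$ tends to $0$ as $r\to\infty$, because $u_j\ne u_i$. The identity permutation therefore dominates, uniformly in $T\ge1$, and
$$\omega_T(\operatorname{pr}y_r)\ge\tfrac12\prod_i|p_i[a_i]|_i^T.$$

In $dy_r$ the inner faces cancel in pairs. Each remaining cell omits one $a_i$, so its support is within bounded distance of $\{0\}\cup\{ru_j:j\ne i\}$. These $u_j$ lie in an open half-space, which gives the bound on the radius. ∎

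**Proposition 4.4.** If $G$ is of type $FP_m$, then $Z_\infty$ is $m$-tame.

This implication was conjectured in [BG]. It is known in finite rank [Åb], and for split extensions or torsion modules [No, Ko]. We need it for all extensions.

*Proof.* Decreasing $m$, we may suppose that $Z_\infty$ is $(m-1)$-tame but not $m$-tame. By Lemma 2.4, Corollary 3.6 is available in degree $m-1$. Apply it to the cycle $dy_r$, with $\epsilon=\eta$ and $R'=R_0$, and then apply Proposition 3.7. We get a chain $w$ of radius at most $(1-\eta)r$ such that $dy_r-dw$ has radius and height bounded independently of $r$.

As in Lemma 4.1(2), its projection bounds a chain $y'$ of size at most $R_2$, with $R_2$ independent of $r$. The chain $\operatorname{pr}(y_r-w)-y'$ is a cycle, so Lemma 4.3 gives
$$(e^{sr}/C)^T\le\|w\|\,(Ce^{s(1-\eta)r})^T+\|y'\|\,e^{CR_2T}.$$
For a fixed large $r$, letting $T\to\infty$ gives a contradiction. ∎

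### 4.3 The general bound

**Theorem 4.5.** Let $k\ge1$ and let $G$ be a metabelian group of type $FP_{k+1}$. There is $C$ such that
$$FV_G^{k+1}(\ell)\le\exp(C\ell^{1/k})\qquad(\ell\ge1).$$

*Proof.* We may assume that $G$ is as in §2. Put $m=k+1$. By Proposition 4.4 and Lemma 2.4, some $Z_b$ is $m$-tame.

Let $z$ be a $k$-cycle of $\mathcal B$ of size at most $R_1$ and mass $\ell$. Lemma 4.2 gives a filling $y$ of mass $O(\ell)$ and size at most $R=C\ell^{1/k}$. The chain $\mathsf sy$ has radius $O(R)$ and height $e^{O(R)}$. Its boundary $\mathsf sz$ has bounded radius and height.

Corollary 3.6, with $R'$ a large constant, replaces $\mathsf sy$ by a filling $y_1$ of $\mathsf sz$ with bounded radius, mass $R^{O(1)}$ and height $e^{O(R)}$. Using the homotopy of Proposition 3.7, put
$$y_2=y_1-d\mathcal Hy_1=T_{\mathcal H}y_1+\mathcal H\mathsf sz.$$
This chain has bounded radius, bounded height and mass $e^{O(R)}$. So $\operatorname{pr}y_2$ is a filling of $z$ of bounded size and mass $e^{O(R)}$. Lemma 4.1(1) concludes the proof. ∎

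For groups of type $F_{k+1}$ and $k\ge2$, the $k$-dimensional Dehn function $\delta_G^k$ is dominated by $FV_G^{k+1}$ [ABDY, §2]. It therefore satisfies the same bound.

### 4.4 The expansive case

In the expansive case, Lemma 2.6 allows us to start each round of reduction with small coefficients.

**Proposition 4.6.** Assume that $A$ is expansive and $Z_+$ is $m$-tame. For each $R_1$, there is $C$ with the following property. Let $y$ be a chain of $\mathcal B$ of degree at most $m$ and size at most $R$, where $R\ge2$, such that $dy$ has size at most $R_1$. There is a chain $w$ of size at most $CR$ such that $y-dw$ has size at most $C$, and both have mass at most $R^C\|y\|$.

*Proof.* The chain $\mathsf sy$ has radius at most $C_1R$ and height at most $R^{C_1}$. Its boundary has bounded radius. In Corollary 3.6 we may take $Z=Z_+$ and any $b>0$, without changing $c$. Choose $b$ with $cbC_1\le\frac14$, and take $R'=R/5$.

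For $R$ large, we obtain a chain $w_1$ of radius at most $2C_1R$ such that $\mathsf sy-dw_1$ has radius at most $R/5$. Both have mass at most $C\|y\|$ and height at most $e^{R/3}$. Thus $y-d\operatorname{pr}w_1$ has size at most $R/2$, and $\operatorname{pr}w_1$ has size $O(R)$. Repeat this $O(\log R)$ times. ∎

**Theorem 4.7.** Assume that $A$ is expansive. Let $\tau\in\{2,3,\dots,\infty\}$ be the least positive number of nonzero weights with sum zero. Let $G$ be of type $FP_m$, with $m\ge2$.

(1) If $m<\tau$, then $FV_G^m$ is bounded by a polynomial.

(2) If $m=\tau$, there is $a>0$ such that $FV_G^m(\ell)\ge\exp(\ell^a)$ for all large $\ell$.

*Proof.* Since weights can be scaled down, $Z_+$ is $m$-tame exactly when $m<\tau$. For (1), apply Proposition 4.6 to the filling given by Lemma 4.2, and use Lemma 4.1(1).

For (2), take $\omega=\omega_1$ and $y_r$ from Lemma 4.3. The reduction results apply in degree $m-1$. Fix a small $\delta>0$. Apply Corollary 3.6 to $dy_r$, with $Z=Z_+$, $\epsilon=\eta$, $R'=\delta r$ and $cb\le\delta/2$. For $r$ large, we get a chain $w_1$ of bounded mass, radius at most $(1-\eta)r$ and height at most $e^{\delta r}$. The cycle
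$$z_1=\operatorname{pr}(dy_r-dw_1)$$
has bounded mass and size at most $3\delta r$.

Proposition 4.6 gives $w_2$ of size at most $3C\delta r$ such that $z_2=z_1-dw_2$ has bounded size. Both $w_2$ and $z_2$ have mass $r^{O(1)}$. The constant $C$ here does not depend on $\delta$. For $\delta$ small enough, Lemma 4.3(1) therefore shows that $\omega(\operatorname{pr}w_1)$ and $\omega(w_2)$ are $o(e^{sr})$.

Every filling $y'$ of $z_2$ then satisfies
$$\omega(y')=\omega(\operatorname{pr}y_r)-\omega(\operatorname{pr}w_1)-\omega(w_2)\ge e^{sr}/C.$$
The form $\omega$ is bounded on simplices of bounded size. Lemma 4.1(2) thus gives $FV_G^m(r^{C})\ge e^{sr}/C$ for all large $r$, and (2) follows by monotonicity. ∎

**Corollary 4.8.** Let $G$ be a metabelian group of type $FP_m$ whose commutator subgroup is a torsion group. Then $FV_G^j$ is polynomially bounded for $2\le j\le m$.

*Proof.* Pass to a finite index subgroup as in §4.1. The ideal $\mathfrak a$ contains a nonzero integer. Hence $A$ is expansive and all places are ultrametric, so $Z_+=Z_\infty$. This set is $m$-tame by Proposition 4.4, and Theorem 4.7(1) applies. ∎

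## 5 Examples

*Optimality.* We recall Gromov's example [Gr]. Let $\mathcal O$ be the ring of integers of a totally real field of degree $k+1$, and $U$ its group of totally positive units. The metabelian group $\mathcal O\rtimes U$ acts properly and cocompactly on
$$\mathbb R^{k+1}\times\Bigl\{t\in\mathbb R^{k+1}:\sum t_i=0\Bigr\},\qquad ds^2=\sum e^{-2t_i}dx_i^2+|dt|^2.$$
To a proper face $\Phi$ of the cube $[0,e^r]^{k+1}$, associate the simplex $\Delta_\Phi$ defined by $t_i\le r$ for all $i$, with equality when $x_i$ varies on $\Phi$.

The products $\Phi\times\Delta_\Phi$ form a $k$-cycle of volume $O(r^k)$, which projects with degree one onto the boundary of the cube. The closed form $dx_1\wedge\dots\wedge dx_{k+1}$ has norm one. So every filling has volume at least $e^{(k+1)r}$. Riemannian and cellular filling functions are equivalent [ABDY, §2], and hence Theorem 4.5 is optimal for every $k$.

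*Modules of rank one.* Let $A=\mathbb Z[1/p_1\cdots p_n]$, where the $p_i$ are distinct primes and $X_i$ acts by $p_i$. The group $A\rtimes\mathbb Z^n$ is of type $F_\infty$, and $A$ is expansive. The nonzero weights point along the negative coordinate axes and along $(\log p_1,\dots,\log p_n)$. Therefore $\tau=n+1$: the functions $FV^2,\dots,FV^n$ are polynomially bounded, and $FV^{n+1}$ is not.

*Modules of infinite rank.* Baumslag's finitely presented group corresponds to $A=\mathbb Z[x,x^{-1},(1+x)^{-1}]$, with $X_1=x$ and $X_2=1+x$. A primitive cube root of unity gives a zero of $\mathfrak a$ on the unit torus, so only Theorem 4.5 applies. After reduction modulo a positive integer, Corollary 4.8 applies. This agrees with the exponential and polynomial Dehn functions found in [KR]. The corollary shows that the polynomial behaviour persists for all torsion modules, whatever their Krull dimension, in every dimension where the filling function is defined.
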